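\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ssubset}{\subset\subset}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Boundary regularity without pseudoconvexity]{A note on boundary regularity of holomorphic maps in $\mathbb{C}^{n}$ without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F:\Omega_1\to\Omega_2$ be a proper holomorphic map between arbitrary smoothly bounded domains in $\C^n$. Suppose that the cluster sets of $F^{-1}$ at the boundary points of $\Omega_2$ are totally disconnected or have area zero. Then $F$ is smooth up to the boundary. In particular, a biholomorphic map which extends continuously extends to a diffeomorphism of the closures, and every CR homeomorphism between compact smooth hypersurfaces in $\C^n$, $n\ge2$, is a $C^\infty$ diffeomorphism.
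\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega_1,\Omega_2\ssubset\C^n$ be domains with $C^\infty$ boundaries, and let $F:\Omega_1\to\Omega_2$ be a proper holomorphic map. We do not assume that the domains are pseudoconvex. Fix smooth functions $\delta_j$ on $\C^n$ which are positive exactly on $\Omega_j$ and equal the signed distance to $b\Omega_j$ near $b\Omega_j$.

The usual proof that $F$ is smooth up to the boundary has two ingredients, and plurisubharmonic functions are the main source of both. The first is the estimate
\begin{align}\label{E:Dist}
 C^{-1}\delta_1^{1/\eta}\le\delta_2\circ F\le C\delta_1^{\eta}\quad\text{on }\Omega_1
\end{align}
for some $C,\eta>0$. For pseudoconvex domains, it follows from the Hopf lemma and the existence of a Diederich--Forn\ae ss exponent \cite{DF77a}. The second is Condition R, which says that the Bergman projection of $\Omega_1$ preserves $C^\infty(\overline\Omega_1)$. If the domains have defining functions which are plurisubharmonic on the boundary, then every $\eta<1$ works in \eqref{E:Dist} by the results of Forn\ae ss and Herbig \cite{FH07,FH08}, and Condition R holds by a theorem of Boas and Straube \cite{BS91}. In general, however, Condition R fails \cite{Bar84,Chr96}.

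We shall show that \eqref{E:Dist} needs no hypothesis at all, and that Condition R is unnecessary as soon as the boundary fibers of $F$ are thin. The \emph{fiber} over $q\in b\Omega_2$ is the compact set
\begin{align*}
 K_q=\bigcap_{r>0}\overline{F^{-1}(B(q,r))}\subset b\Omega_1 .
\end{align*}
Call a compact set $K\subset b\Omega_1$ \emph{untwisted} if for each $\vartheta>0$ there is a holomorphic vector field $Y$, defined in a neighborhood of $K$, such that
\begin{align}\label{E:Untwisted}
 |\im Y\delta_1|<\vartheta\re Y\delta_1\quad\text{on }K.
\end{align}
Totally disconnected sets are untwisted, and so are sets of two-dimensional Hausdorff measure zero (see Section \ref{SS:Example}).

\begin{theorem}\label{T:Main}
Let $F:\Omega_1\to\Omega_2$ be a proper holomorphic map between smoothly bounded domains in $\C^n$. Then \eqref{E:Dist} holds. If $K_q$ is untwisted for every $q\in b\Omega_2$, then $F\in C^\infty(\overline\Omega_1)$.
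\end{theorem}

The following consequences involve no assumption on the Levi form.

\begin{corollary}\label{C:Main}
Let $\Omega_1,\Omega_2\ssubset\C^n$ be smoothly bounded domains.
\begin{enumerate}
\item[(i)] A biholomorphic map $\Omega_1\to\Omega_2$ which extends continuously to $\overline\Omega_1$ extends to a $C^\infty$ diffeomorphism $\overline\Omega_1\to\overline\Omega_2$.
\item[(ii)] Let $M_1,M_2\subset\C^n$, $n\ge2$, be compact, connected, smooth real hypersurfaces without boundary. Every continuous CR map $M_1\to M_2$ with finite fibers is $C^\infty$. Every CR homeomorphism $M_1\to M_2$ is a $C^\infty$ diffeomorphism.
\item[(iii)] If $\Omega_1$ satisfies Condition R, then every proper holomorphic map $\Omega_1\to\Omega_2$ extends smoothly to $\overline\Omega_1$.
\end{enumerate}
\end{corollary}

Part (ii) is false for germs of hypersurfaces, since a CR homeomorphism can be singular along a complex curve. What remains true locally is that the singular set obeys the same maximum principle as a complex curve.

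\begin{theorem}\label{T:Local}
Let $F:D_1\to D_2$ be a proper holomorphic map between bounded domains in $\C^n$ which is continuous on $\overline D_1$. Let $M\subset bD_2$ be relatively open. Suppose that $D_2$ is smoothly bounded near $M$, that $D_1$ is smoothly bounded near $F^{-1}(M)$, and that $K_q=F^{-1}(q)$ is untwisted for all $q\in M$. Let $\Sigma$ be the set of $q\in M$ such that $F$ is not smooth up to the boundary in any neighborhood of $K_q$. Then no smooth strictly plurisubharmonic function, defined near a point of $\Sigma$, has a local maximum on $\Sigma$. In particular, $\Sigma$ has no isolated points.
\end{theorem}

Smooth extension of biholomorphic maps was proved by Fefferman \cite{Fef74} for strictly pseudoconvex domains, by Bell and Ligocka \cite{BL80} when both domains satisfy Condition R, and by Bell \cite{Bel81} for pseudoconvex domains one of which satisfies Condition R. For pseudoconvex domains, part (iii) of Corollary \ref{C:Main} is due to Bell and Catlin \cite{BC82} and to Diederich and Forn\ae ss \cite{DF82}. See \cite{Fu,McN} for variants of these hypotheses and \cite{PSS} for a survey. Continuous CR maps with finite fibers were known to be smooth between pseudoconvex hypersurfaces of finite type, by Bell and Catlin \cite{BC88}, and between real-analytic hypersurfaces of finite type, by Diederich and Pinchuk \cite{DP03}. Krantz \cite{Kra} studies biholomorphic maps of general pseudoconvex domains under a Lipschitz hypothesis, and suggests that H\"older continuity of any order should suffice. Part (i) shows that continuity suffices, for all smoothly bounded domains. We do not prove that the hypothesis on the fibers in Theorem \ref{T:Main} is always satisfied.

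Our proof uses Bell's integration by parts \cite{Bel81} and the division theorem of \cite{BC82,DF82}. Vector fields as in \eqref{E:Untwisted} were used by Barrett \cite{Bar86} to estimate the Bergman projection. The proof of \eqref{E:Dist} is a quantitative relative of the propagation theorem of Hanges and Treves \cite{HT83}. The idea that a Sobolev index behaves like a superharmonic function goes back to Duistermaat and H\"ormander \cite{DH72}. Here it is applied to the Sobolev index of the Jacobian of $F$ and its multiples, regarded as a function on the \emph{target}.

\medskip

In Section \ref{S:Obstruction}, we define this index, give examples, and explain the idea. Theorem \ref{T:Main} is proved in Section \ref{S:Main}, Corollary \ref{C:Main} in Section \ref{S:Cor}, and Theorem \ref{T:Local} in Section \ref{S:Local}.

\section{The obstruction}\label{S:Obstruction}

We write $\delta=\delta_1$ and $u=\det F'$. Since $F$ is a finite branched covering, $u\in L^2(\Omega_1)$. Cauchy's estimates give $|u|\lesssim\delta^{-n}$. The symbol $\nabla^j$ stands for the collection of all \emph{holomorphic} derivatives $\partial^\beta=\partial^{|\beta|}/\partial z^\beta$ of order $j$, also when it is applied to a function which is not holomorphic.

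\subsection{Two formulas}
For an integer $m\geq1$ and $0\le j\le m$, set
\begin{align*}
 \Phi_j=\sum_{|\gamma|\le m}|\nabla^j(uF^\gamma)|.
\end{align*}
Let $v$ be holomorphic on $\Omega_1$ and $\varphi$ smooth on $\C^n$. Holomorphic derivatives annihilate $\overline F$. Hence $\nabla^j(v\cdot\varphi\circ F)(z)$, $j\le m$, is unchanged if $\varphi$ is replaced by the holomorphic polynomial $\sum_{|\beta|\le m}\partial^\beta\varphi(F(z))(w-F(z))^\beta/\beta!$. This gives the pointwise inequality
\begin{align}\label{E:Taylor}
 |\nabla^j(v\cdot\varphi\circ F)|\lesssim\sum_{|\beta|\le m}|(\partial^\beta\varphi)\circ F|\sum_{|\gamma|\le m}|\nabla^j(vF^\gamma)|,\qquad j\le m.
\end{align}

Next, let $\rho$ be a local defining function of a smoothly bounded domain, positive inside. Let $a$ be smooth in the interior and supported in a compact part of the neighborhood where $\rho$ is defined. Let $Z$ be a smooth $(1,0)$-vector field with $Z\rho=1$ near the support of $a$, and put $Z^\dagger a=Za+(\operatorname{div}Z)a$. Suppose that $\rho^j\nabla^ja\in L^2$ for $j\le N$, and that $g\in L^2$ is holomorphic. Since $Z\bar g=0$, repeated integration by parts gives Bell's formula
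\begin{align}\label{E:Parts}
 \int a\,\bar g\,dV=\frac{(-1)^N}{N!}\int\rho^N\,(Z^\dagger)^Na\;\bar g\,dV .
\end{align}
To justify each step, insert a cutoff function of $\rho/t$ and let $t\to0$.

\subsection{The Sobolev index}\label{SS:Index}
Let $f$ be holomorphic on $\Omega_1$ and $s\in\mathbb R$. By Cauchy's estimates and Hardy's inequality, the condition $\delta^{k-s}\nabla^kf\in L^2(\Omega_1)$ is the same for all nonnegative integers $k>s$. If it holds, we say that $f$ \emph{has order} $s$. For $s\ge0$ this is the usual description of the holomorphic functions in the Sobolev space $W^s$; compare \cite[Section 4]{JK95}. In particular, order $0$ means $f\in L^2$, and a function which has every order is in $C^\infty(\overline\Omega_1)$. The same statements hold near a compact subset of the boundary, if neighborhoods are allowed to shrink.

For $q\in b\Omega_2$ define
\begin{align*}
 s_m(q)=\sup\left\{s<m\;:\;\delta^{m-s}\Phi_m\in L^2(F^{-1}(B))\text{ for some neighborhood $B$ of }q\right\}.
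\end{align*}
The function $s_m:b\Omega_2\to[0,m]$ is lower semicontinuous. If $F$ is smooth up to the boundary, then $s_m\equiv m$. We shall see that the only obstruction to smoothness is that $\min s_m$ might stay bounded as $m\to\infty$.

\subsection{Examples \& idea of the proof}\label{SS:Example}
A totally disconnected compact set $K\subset b\Omega_1$ is untwisted, because the inner normal can be approximated on $K$ by locally constant vector fields. If $K$ has two-dimensional Hausdorff measure zero, then its projections to the coordinate axes have area zero. By the Hartogs--Rosenthal theorem, each $\bar z_j$ is then a uniform limit on $K$ of rational functions of $z_j$ without poles on $K$. By the Stone--Weierstrass theorem, every continuous function on $K$ is a uniform limit of functions holomorphic near $K$. So $K$ is untwisted in this case too.

On the other hand, the annulus in the boundary of a worm domain \cite{DF77b} is not untwisted. On it, \eqref{E:Untwisted} would produce a holomorphic function whose imaginary part is within $\vartheta$ of $\log|z_2|^2$. This is impossible for small $\vartheta$, since a holomorphic function has the same mean over all concentric circles.

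Thin fibers alone do not give local regularity. The map
\begin{align*}
 (z_1,z_2)\longmapsto(z_1,z_2+\sqrt{z_1})
\end{align*}
is an automorphism of the half-space $\{\re z_1>0\}$ and a homeomorphism of its closure. It is singular along the line $z_1=0$, and its Sobolev index is constant on that line. Thus the boundedness of the domains has to be used.

We use it by choosing a point $q$ where $\lambda|w|^2-s_m(w)$ is maximal, for a small $\lambda>0$. Then
\begin{align}\label{E:Peak}
 s_m(w)\ge s_m(q)+\re P(w)+\lambda|w-q|^2,\qquad P(w)=2\lambda\langle w-q,q\rangle .
\end{align}
At distance $\epsilon$ from $b\Omega_1$, multiplication by $\epsilon^{-P\circ F}$ lowers the index by $\re P$. By \eqref{E:Peak}, the singularity of $f=uF^\gamma\epsilon^{-P\circ F}$ is therefore concentrated near the single fiber $K_q$, up to errors which are smaller by a power of $\epsilon$. But $f$ is still $u$ times a smooth function of $F$. So \eqref{E:Parts}, applied on $\Omega_2$, shows that $f$ is almost orthogonal to holomorphic functions which are concentrated near the boundary. Near an untwisted fiber, we can construct such a function whose inner product with $f$ dominates a Sobolev norm of $f$. This forces the index at $q$ to be larger than it is.

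\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

\subsection{The distance estimate}\label{SS:Dist}
We prove both halves of \eqref{E:Dist} at once. Let $(D,D')$ be $(\Omega_1,\Omega_2)$ or $(\Omega_2,\Omega_1)$, with boundary distances $d$ and $d'$. Let $\Gamma\subset D\times D'$ be the graph of $F$. Both projections of $\Gamma$ are finite branched coverings. We must show that $d'(y)\gtrsim d(x)^C$ for $(x,y)\in\Gamma$.

Each coordinate of the points $y$ over $x$ is a root of a monic polynomial of fixed degree $\ell$, whose coefficients are bounded holomorphic functions of $x$. If these coefficients vary by $O(t)$ on a ball in $D$, then the roots stay within $O(t^{1/\ell})$ of the roots at the center. So $y$ varies by $O(t^{1/\ell})$ on each component of $\Gamma$ over that ball. In particular, for $0<t\le1/2$,
\begin{align}\label{E:Roots}
 y\text{ varies by }O(t^{1/\ell})\text{ on each component of $\Gamma$ over }B(x,t\,d(x)).
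\end{align}
The same remarks apply with the roles of $x$ and $y$ exchanged.

For $y\in D'$, let $R(y)$ be the largest $r$ such that the Taylor series at $y$ of every bounded holomorphic function $h$ on $D'$ converges on $B(y,r)$. The sum of this series is bounded by $\sup|h|$, as one sees by considering $1/(h-c)$ for $|c|>\sup|h|$. Hence $R$ is finite, and
\begin{align*}
 \frac1{R(y)}=\sup\left\{\left|\partial_e^jh(y)/j!\right|^{1/j}\;:\;\sup|h|\le1,\ |e|=1,\ j\ge1\right\}.
\end{align*}
Clearly $R\ge d'$, and $R$ is $1$-Lipschitz along segments in $D'$. Thus $-\log R$ is continuous and plurisubharmonic.

Choose $t_0>0$ with the following property. If $p\in bD'$ has inner unit normal $\nu$, then
\begin{align*}
 y+t\nu\in D'\ \text{ and }\ d'(y+t\nu)\ge t/2\qquad\text{for } y\in D'\cap B(p,2t_0),\ 0<t\le t_0.
\end{align*}
By \eqref{E:Roots}, there is a $c>0$ such that $y$ varies by less than $t_0$ on each component of $\Gamma$ over any ball $B=B(x_0,c\,d(x_0))$.

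\begin{lemma}\label{L:Harnack}
Let $0<r\le t_0$. If $R\ge r$ at all points of $\Gamma$ over the concentric ball $\frac14B$, then $R\ge r/10$ at all points of $\Gamma$ over $\frac12B$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a component of $\Gamma$ over $B$. If $d'\ge t_0$ on $\Gamma_0$, there is nothing to prove. Otherwise $y\in B(p,2t_0)$ on $\Gamma_0$ for some $p\in bD'$. Set $t=r/10$ and
\begin{align*}
 v(x)=\min\left\{\log\big(R(y+t\nu)/t\big)\;:\;(x,y)\in\Gamma_0\right\}.
\end{align*}
This function is continuous on $B$ and plurisuperharmonic off the branch locus, hence on all of $B$. We have $v\ge\log\frac12$ on $B$ and $v\ge\log9$ on $\frac14B$. The minimum principle on annuli in the complex lines through $x_0$ gives
\begin{align*}
 v\ge\tfrac12\log9+\tfrac12\log\tfrac12>\log2\quad\text{on }\tfrac12B.
\end{align*}
Therefore $R(y)\ge R(y+t\nu)-t\ge t$ over $\frac12B$.
\end{proof}

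Apply the lemma to a chain of balls centered on a normal to $bD$. Start at a fixed depth, and decrease the depth by a factor of at most $(1-c/4)^{-1}$ at each step. A point $x$ is reached in $O(|\log d(x)|)$ steps, so $R(y)\gtrsim d(x)^C$ on $\Gamma$.

If $d'(y)\ge R(y)/2$, we are done. Otherwise, every bounded holomorphic function on $D'$ varies by $O(d'(y)/R(y))$ on the ball $B(y,d'(y))$. So the first coordinate varies by $O((d'(y)/R(y))^{1/\ell'})$, for a fixed $\ell'$, on the component of $\Gamma$ over this ball which contains $(x,y)$. That component projects onto the ball. By properness, it comes arbitrarily close to $bD$. Hence $d(x)\lesssim(d'(y)/R(y))^{1/\ell'}$, and \eqref{E:Dist} follows.

\medskip

We record one consequence. Let $z\in\Omega_1$. By \eqref{E:Roots} and \eqref{E:Dist}, the image of $B(z,\delta(z)/2)$ contains a ball of radius $\gtrsim\delta(z)^C$ when $z$ is near $b\Omega_1$. So, with another $C$,
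\begin{align}\label{E:Jac}
 \int_{B(z,\delta(z)/2)}|u|^2\,dV\gtrsim\delta(z)^C .
\end{align}

\subsection{Improvement of the index}
The next proposition is the main step.

\begin{proposition}\label{P:Gain}
Let $q\in b\Omega_2$ have an untwisted fiber, and let $s\ge0$ and $m>2s+2$. Suppose that there are an open neighborhood $U$ of $K_q$, a holomorphic polynomial $P$ with $P(q)=0$, and a $\lambda>0$ such that
\begin{enumerate}
\item[(a)] $|P\circ F|\le1/10$ on $U\cap\Omega_1$,
\item[(b)] $\delta^{m-s-3/4}\Phi_j\in L^2(U\cap\Omega_1)$ for $j<m$,
\item[(c)] $s_m(w)\ge s+\re P(w)+\lambda|w-q|^2$ for $w\in b\Omega_2\cap\overline{F(U\cap\Omega_1)}$.
\end{enumerate}
Then $s_m(q)>s$.
\end{proposition}

\begin{proof}
We may decrease $\lambda$ so that $\lambda|w-q|^2\le1/10$ on $\overline\Omega_2$. Let $0<\epsilon<1/2$. All constants below are independent of $\epsilon$. Those denoted by $c_m$ and $C_m$ depend only on $m$.

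\medskip
\noindent\emph{Step 1: Localization.} Set
\begin{align*}
 \omega(x)=x^{2m-2s}\min\left(\frac x\epsilon,\frac\epsilon x\right)^{1/2},\qquad
 \|v\|^2=\int_{U\cap\Omega_1}\omega(\delta)|v|^2\,dV.
\end{align*}
Then
\begin{align}\label{E:Weight}
 \|v\|\le\epsilon^\alpha\|\delta^{m-s-\alpha}v\|_{L^2(U\cap\Omega_1)}\qquad\text{for }|\alpha|\le1/4.
\end{align}
Call a function $v$ depending on $\epsilon$ \emph{small} if $\|v\|=O(\epsilon^c)$ for some $c>0$, and \emph{moderate} if $\|v\|=O(\epsilon^{-c})$ for every $c>0$.

Fix $\gamma$ with $|\gamma|\le m$, and put
\begin{align*}
 E=\epsilon^{-P\circ F},\qquad f=uF^\gamma E,\qquad \Psi_j=|\log\epsilon|^m|E|\,\Phi_j .
\end{align*}
By \eqref{E:Taylor}, for each fixed smooth function $\chi$,
\begin{align}\label{E:Major}
 |\nabla^j(f\cdot\chi\circ F)|\lesssim\Psi_j,\qquad j\le m.
\end{align}
We claim that
\begin{align}
 &\delta\Psi_m\text{ and }\delta^{-1/2}\Psi_j,\ j<m,\text{ are small},\label{E:Lower}\\
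 &\Psi_m\text{ is moderate, and small on }\{|F-q|\ge r\}\text{ for each }r>0.\label{E:Top}
\end{align}
By (a), $|E|\le\epsilon^{-1/10}$. By (c) and compactness, $\delta^{m-s+1/5}\Phi_m\in L^2(U\cap\Omega_1)$. Together with (b) and the case $\alpha=1/4$ of \eqref{E:Weight}, this gives \eqref{E:Lower}. The same choice of $\alpha$ shows that $\Psi_m$ is small on compact subsets of $\Omega_1$.

Now let $w$ be as in (c), and let $0<\theta<1/10$. Use \eqref{E:Weight} with $\alpha=\re P(w)+\lambda|w-q|^2-\theta$. If $B$ is a small enough neighborhood of $w$, then the restriction of $\Phi_m$ to $F^{-1}(B)$ has norm $O(\epsilon^\alpha)$, and $|E|\le\epsilon^{-\re P(w)-\theta}$ there. So the restriction of $\Psi_m$ to $F^{-1}(B)$ has norm $O(\epsilon^{\lambda|w-q|^2-3\theta})$. A finite covering yields \eqref{E:Top}.

\medskip
\noindent\emph{Step 2: Coordinates near the fiber.} Let $\vartheta>0$ be a small number, to be chosen depending only on $m$, and take $Y$ as in \eqref{E:Untwisted} for $K=K_q$. The flow $\Theta_x$ of the real vector field $Y+\overline Y$ consists of holomorphic maps and enters $\Omega_1$ transversally near $K_q$. We use $(\zeta,x)\mapsto\Theta_x(\zeta)$ as coordinates on a neighborhood of $\overline S\times[0,2x_0]$ contained in $U$. Here $S$ is a small neighborhood of $K_q$ in $b\Omega_1$, and $x_0>0$ is small.

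In these coordinates, $x$ is comparable to $\delta$ and $Y+\overline Y=\partial_x$. The vector field $T=Y-\overline Y$ commutes with $\partial_x$. Hence
\begin{align*}
 T=\tau(\zeta)\partial_x+T',
\end{align*}
where $T'$ is a vector field on $S$. At $x=0$ we find $\tau=i\im Y\delta/\re Y\delta$, so we may assume $|\tau|\le\vartheta$. Note that $Yx=(1+\tau)/2$. Also $dV=(1+O(x))\,dx\,d\zeta$ for a smooth positive measure $d\zeta$ on $S$. The norm
\begin{align*}
 \|v\|_*^2=\int_S\int\omega(x)|v|^2\,dx\,d\zeta
\end{align*}
is equivalent to $\|v\|$ for functions on $S\times(0,2x_0)$. We extend such functions by zero to larger $x$.

Set $k(h)=\omega(h)h^{-m-1}$. Since $m>2s+2$, both $\omega$ and $k$ are increasing, and $k(2h)\le C_mk(h)$. For $x_1\le x_2$ we have
\begin{align*}
 \frac{x_1^mk(x_2)}{\sqrt{\omega(x_1)\omega(x_2)}}\le\frac1{x_2}\left(\frac{x_1}{x_2}\right)^{s-1/4}\le x_1^{-1/4}x_2^{-3/4}.
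\end{align*}
Schur's test with the function $x^{-1/2}$ now gives
\begin{align}\label{E:Schur}
 \int_S\iint\min(x_1,x_2)^mk(\max(x_1,x_2))\,|v_1(\zeta,x_1)v_2(\zeta,x_2)|\,dx_1dx_2d\zeta\le C_m\|v_1\|_*\|v_2\|_* .
\end{align}
In particular, the sesquilinear form
\begin{align*}
 \mathcal B(v_1,v_2)=\int_S\int_0^{x_0}\!\!\int_0^{x_0}x^mk(h)\,v_1(\zeta,x)\overline{v_2(\zeta,x+h)}\,dh\,dx\,d\zeta
\end{align*}
satisfies $|\mathcal B(v_1,v_2)|\le C_m\|v_1\|_*\|v_2\|_*$.

Choose a smooth function $\psi$ with compact support in $S\times[0,x_0)$ which equals $1$ near $K_q$. Choose $r>0$ so small that $\psi=1$ on $F^{-1}(B(q,3r))$ and $d\delta_2\neq0$ on $B(q,3r)$. Set
\begin{align*}
 b=\psi\,Y^mf .
\end{align*}
By Step 1, $Y^mf$ and $b$ are moderate, while $xY^mf$ and $Y^mf-b$ are small. We shall prove that $b$ is small.

\medskip
\noindent\emph{Step 3: An upper bound for $\mathcal B$.} Let $\chi\in C_c^\infty(B(q,2r))$ equal $1$ on $B(q,r)$. Put $\varphi(w)=\chi(w)w^\gamma\epsilon^{-P(w)}$, and
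\begin{align*}
 a=f\cdot\chi\circ F=u\cdot\varphi\circ F,\qquad g=\int_0^{x_0}k(h)\,(Y^mf)\circ\Theta_h\,dh .
\end{align*}
The function $g$ is holomorphic on $S\times(0,x_0)$. We have $k(h)\lesssim\epsilon^{1/2}$, and $|Y^mf|\lesssim\epsilon^{-1/10}\delta^{-n-m}$ by Cauchy's estimates. Thus
\begin{align}\label{E:gBound}
 |g|\lesssim\epsilon^{2/5}\delta^{-n-m}.
\end{align}
For small $t>0$, the function $g_t=g\circ\Theta_t$ is bounded and holomorphic on $F^{-1}(B(q,3r))$, and satisfies \eqref{E:gBound} uniformly in $t$. We compute $\int a\,\bar g_t\,dV$ in two ways.

First, we pass to $\Omega_2$. The function $\tilde g_t(w)=\sum_{F(z)=w}g_t(z)/u(z)$ is square integrable on $\Omega_2\cap B(q,3r)$ and holomorphic off the critical values of $F$. So it is holomorphic there. We change variables, apply \eqref{E:Parts} with $\rho=\delta_2$, and change variables back. This gives
\begin{align}\label{E:Bell}
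 \int_{\Omega_1}a\,\bar g_t\,dV=\int_{\Omega_2}\varphi\,\overline{\tilde g_t}\,dV
 =\frac{(-1)^N}{N!}\int_{\Omega_1}u\cdot\big(\delta_2^N(Z^\dagger)^N\varphi\big)\circ F\cdot\bar g_t\,dV.
\end{align}
Take $N$ with $\eta N\ge2n+m$. By \eqref{E:Dist}, (a) and \eqref{E:gBound}, the last integral is $O(\epsilon^{3/10}|\log\epsilon|^N)$, uniformly in $t$.

Second, we apply \eqref{E:Parts} on $\Omega_1$, with $\rho=x$, with $N=m$, and with the vector field $Z_1=2Y/(1+\tau)$. We obtain
\begin{align*}
 \int_{\Omega_1}a\,\bar g_t\,dV=\frac{(-2)^m}{m!}\,\mathcal B\big(v,(Y^mf)\circ\Theta_t\big),\qquad v=2^{-m}(1+O(x))(Z_1^\dagger)^ma .
\end{align*}
Let $\beta=(1+\tau)^{-m}$. The operator $2^{-m}(Z_1^\dagger)^m-\beta Y^m$ involves only holomorphic derivatives of order less than $m$. Moreover, $Y^ma=b$ where $|F-q|<r$. So $v-\beta b$ is small by \eqref{E:Major}--\eqref{E:Top}.

Since $\omega$ is increasing, the translates $(Y^mf)(\zeta,x+t)$ converge to $Y^mf$ in $\|\cdot\|_*$ as $t\to0$. Comparing the two computations, we get $\mathcal B(v,Y^mf)=O(\epsilon^{1/4})$. On a pair consisting of a small and a moderate function, $\mathcal B$ is $O(\epsilon^c)$ for some $c>0$. Therefore
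\begin{align}\label{E:Upper}
 \mathcal B(\beta b,b)=O(\epsilon^c)\quad\text{for some }c>0.
\end{align}

\medskip
\noindent\emph{Step 4: A lower bound for $\mathcal B$.} For $h_1,h_2>0$ write $b_i(\zeta,x)=b(\zeta,x+h_i)$, and let
\begin{align*}
 I(h_1,h_2)=\int_S\int_0^\infty x^m\,b_1\bar b_2\,dx\,d\zeta .
\end{align*}
Since $b$ vanishes for $x\ge x_0$, we have $\mathcal B(b,b)=\int_0^\infty k(h)I(0,h)\,dh$. We compare this with
\begin{align}\label{E:Diag}
 \int_0^\infty k(h)I(\tfrac h2,\tfrac h2)\,dh=\int_S\int_0^\infty|b|^2\int_0^{2x}(x-\tfrac h2)^mk(h)\,dh\,dx\,d\zeta\ge c_m\|b\|_*^2 .
\end{align}
The inequality follows by keeping only $x/2\le h\le x$.

Now $\partial_x=T+2\overline Y$ and $\overline T=-T$. Hence
\begin{align*}
 (\partial_{h_1}-\partial_{h_2})I=\int_S\int_0^\infty x^m\left[T(b_1\bar b_2)+2(\overline Yb_1)\bar b_2-2b_1Y\bar b_2\right]dx\,d\zeta .
\end{align*}
We integrate the first term by parts, using $|Tx^m|\le m\vartheta x^{m-1}$. In the other two terms we use $\overline Yb=(\overline Y\psi)Y^mf$. Let $e=|Y^mf|$, and let $e_1,e_2$ be its translates. Then
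\begin{align*}
 |(\partial_{h_1}-\partial_{h_2})I|\le\int_S\int_0^\infty x^{m-1}\left[m\vartheta|b_1b_2|+C(x+h_1)e_1e_2\right]dx\,d\zeta .
\end{align*}
The difference between $\mathcal B(b,b)$ and the left hand side of \eqref{E:Diag} is at most
\begin{align*}
 \iint k(h_1+h_2)\,|(\partial_{h_1}-\partial_{h_2})I|\,dh_1dh_2 .
\end{align*}
Substitute $x_i=x+h_i$, use $k(h_1+h_2)\le C_mk(\max(x_1,x_2))$, and integrate over $0<x<\min(x_1,x_2)$. By \eqref{E:Schur}, the result is at most $C_m\vartheta\|b\|_*^2+C\|xe\|_*\|e\|_*$. The last term is $O(\epsilon^c)$, since $xe$ is small and $e$ is moderate. Finally, $|\beta-1|\le C_m\vartheta$. Altogether,
\begin{align*}
 \re\mathcal B(\beta b,b)\ge(c_m-C_m\vartheta)\|b\|_*^2-O(\epsilon^c).
\end{align*}
We choose $\vartheta$ so that $C_m\vartheta\le c_m/2$. Then \eqref{E:Upper} shows that $b$ is small.

\medskip
\noindent\emph{Step 5: Conclusion.} Near $K_q$, each $\partial/\partial z_j$ is the sum of a bounded multiple of $Y$ and a bounded $(1,0)$-vector field $L$ with $L\delta=0$. So $|\nabla^mf|$ is bounded by $|Y^mf|$, by derivatives of lower order, and by terms $|L\nabla^{m-1}f|$.

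The function $\delta$ is comparable to $\delta(z)$ on a polydisc centered at $z$ with radius $c\,\delta(z)$ in the complex normal direction and radius $c\,\delta(z)^{1/2}$ in the complex tangential directions. Cauchy's estimate on these polydiscs and Fubini's theorem show that the restriction of $L\nabla^{m-1}f$ to $F^{-1}(B(q,r))$ has norm $\lesssim\|\delta^{-1/2}\nabla^{m-1}f\|$. By \eqref{E:Lower} and Step 4, $\nabla^mf$ is therefore small on $F^{-1}(B(q,r))$.

Thus there is a $c_0>0$ such that $\sum_{|\gamma|\le m}|\nabla^m(uF^\gamma E)|$ has norm $O(\epsilon^{c_0})$ on $F^{-1}(B(q,r))$. By \eqref{E:Taylor} with $v=uE$ and $\varphi=w^\gamma\epsilon^{P}$,
\begin{align*}
 \Phi_m\lesssim|\log\epsilon|^m|E|^{-1}\sum_{|\gamma|\le m}|\nabla^m(uF^\gamma E)|.
\end{align*}
Let $B\subset B(q,r)$ be a neighborhood of $q$ on which $|P|<c_0/3$. Then $\Phi_m$ has norm $O(\epsilon^{c_0/2})$ on $F^{-1}(B)$. In particular,
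\begin{align*}
 \int_{F^{-1}(B)\cap\{\epsilon\le\delta\le2\epsilon\}}\delta^{2m-2s}\Phi_m^2\,dV\lesssim\epsilon^{c_0}.
\end{align*}
Summing over dyadic values of $\epsilon$, we obtain $\delta^{m-s-c_0/4}\Phi_m\in L^2(F^{-1}(B))$. Hence $s_m(q)>s$.
\end{proof}

\subsection{Division by the Jacobian}
The following is the division theorem of \cite{BC82,DF82}. We include a short proof, which makes it plain that the statement is local and does not involve pseudoconvexity.

\begin{lemma}\label{L:Div}
Let $W$ be a neighborhood of $p\in b\Omega_1$, and let $v$ and $h$ be holomorphic on $W\cap\Omega_1$, with $h$ bounded. Suppose that $vh^N\in C^\infty(W\cap\overline\Omega_1)$ for all $N\ge0$, and that $v$ does not vanish to infinite order at $p$. Then $h$ is smooth up to the boundary near $p$.
\end{lemma}

\begin{proof}
There are an integer $\ell\geq0$ and a small open set of vectors $\nu$ such that $|\partial_\nu^\ell v(z)|\ge c>0$ for these $\nu$ and all $z\in\Omega_1$ near $p$. Expand
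\begin{align*}
 v(z+t\nu)=\sum v_it^i,\qquad h(z+t\nu)=\sum h_it^i .
\end{align*}
It suffices to show that each $h_j$ is bounded, uniformly in $z$ and $\nu$. Assume that this is known for $h_0,\dots,h_{j-1}$, and consider a pair $(z,\nu)$ with $|h_j|\ge1$. Write
\begin{align*}
 H(t)=h(z+t\nu)-\sum_{i<j}h_it^i=h_jt^j(1+e(t)),\qquad e(0)=0.
\end{align*}
By the binomial formula and the hypotheses, each Taylor coefficient of $v(z+t\nu)H(t)^N$ is uniformly bounded. The coefficient of $t^{jN+\ell}$ is $h_j^NQ(N)$, where $Q(N)$ is the coefficient of $t^\ell$ in $v(z+t\nu)(1+e(t))^N$. Now $Q$ is a polynomial in $N$ of degree at most $\ell$, and $Q(0)=v_\ell$. Its differences of order $\ell+1$ vanish, so
\begin{align*}
 c/\ell!\le|Q(0)|\le2^{\ell+1}\max_{1\le N\le\ell+1}|Q(N)|\lesssim|h_j|^{-1}.
\end{align*}
Thus $h_j$ is bounded.
\end{proof}

By \eqref{E:Jac}, $u$ cannot vanish to infinite order at a boundary point. So the lemma shows that
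\begin{align}\label{E:Reduce}
 \text{if all $uF^\gamma$ are smooth up to the boundary, then so is $F$.}
\end{align}

\subsection{End of the proof}
Assume that all fibers are untwisted. Let $\sigma\ge0$ be the supremum of those $s$ for which all the functions $uF^\gamma$ have order $s$. By \eqref{E:Reduce}, it suffices to show that $\sigma=\infty$.

Suppose that $\sigma<\infty$, and fix $m>2\sigma+4$. Clearly $s_m\ge\sigma$. If $s_m>\sigma$ held everywhere, compactness would give $\delta^{m-s}\Phi_m\in L^2(\Omega_1)$ for some $s\in(\sigma,m)$. By \eqref{E:Taylor}, all $uF^\gamma$ would then have order $s$. Hence $\min s_m=\sigma$.

Choose $\lambda>0$ with $\lambda|w|^2\le1/40$ on $\overline\Omega_2$. Let $q\in b\Omega_2$ be a maximum point of the upper semicontinuous function $\lambda|w|^2-s_m(w)$, and set $s=s_m(q)$. Then $s\le\sigma+1/40$. Take $U=\C^n$ and $P$ as in \eqref{E:Peak}. Conditions (a) and (c) of Proposition \ref{P:Gain} hold by construction. Condition (b) holds because $s-1/4<\sigma$, so that all $uF^\gamma$ have order $s-1/4$. The proposition gives $s_m(q)>s$, a contradiction. This proves Theorem \ref{T:Main}.

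\section{Proof of Corollary \ref{C:Main}}\label{S:Cor}

Let $F$ be as in part (i). Since $F$ is continuous on $\overline\Omega_1$, the boundary fibers of the map $F^{-1}:\Omega_2\to\Omega_1$ are single points. By Theorem \ref{T:Main}, $F^{-1}\in C^\infty(\overline\Omega_2)$. Then the boundary fibers of $F$ are single points as well, and so $F\in C^\infty(\overline\Omega_1)$. This proves (i).

\medskip

For part (ii), let $\Omega_j$ be the bounded component of $\C^n\setminus M_j$. By the Hartogs--Bochner theorem, a continuous CR map $M_1\to M_2$ extends to a continuous map $F:\overline\Omega_1\to\C^n$ which is holomorphic on $\Omega_1$. Suppose that the fibers on $M_1$ are finite. For each $w\in\C^n$, the analytic set $F^{-1}(w)\cap\Omega_1$ has only finitely many limit points on $M_1$. A component of positive dimension would, by the Remmert--Stein theorem, have a compact analytic set as its closure, which is impossible. So $F$ has discrete fibers in $\Omega_1$, and is therefore open.

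The boundary of the bounded open set $F(\Omega_1)$ is contained in $M_2$. Hence $F(\Omega_1)$ does not meet the unbounded connected set $\C^n\setminus\overline\Omega_2$. Being open, it lies in $\Omega_2$. Thus $F:\Omega_1\to\Omega_2$ is proper and has finite boundary fibers. By Theorem \ref{T:Main}, it is smooth up to the boundary.

Suppose now that $F$ is injective on $M_1$. By the maximum principle, $u(p)\ne0$ at some $p\in M_1$, and $F$ is injective near $p$. Since $K_{F(p)}=\{p\}$, the points of $\Omega_2$ near $F(p)$ have only one preimage. So $F$ has degree one and is biholomorphic, and part (i) applies.

\medskip

For part (iii) we repeat Bell's argument \cite{Bel81}, with \eqref{E:Dist} now available in general. Split $w^\gamma$ into a smooth function supported near $b\Omega_2$ and one with compact support in $\Omega_2$. The computation \eqref{E:Bell} then shows that, for each $N$, there is a $\varphi_N\in C^\infty(\overline\Omega_2)$ such that $uF^\gamma$ is the Bergman projection of $u\cdot(\delta_2^N\varphi_N)\circ F$. By \eqref{E:Dist} and Cauchy's estimates, the latter function lies in any prescribed space $C^\ell(\overline\Omega_1)$ once $N$ is large. Condition R and the closed graph theorem give, for each $j$, an $\ell$ such that the projection maps $C^\ell(\overline\Omega_1)$ into $C^j(\overline\Omega_1)$. Hence $uF^\gamma\in C^\infty(\overline\Omega_1)$ for all $\gamma$, and \eqref{E:Reduce} proves (iii).

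\section{Proof of Theorem \ref{T:Local}}\label{S:Local}

Let $q\in M$. Since $F$ is continuous on $\overline D_1$, the preimages of balls about $q$ form a neighborhood basis of $K_q$ in $\overline D_1$. The argument of Section \ref{SS:Dist} uses only short normal segments near $q$ or $K_q$ and the points of $\Gamma$ over small balls along them. All of these stay near the smooth parts of the boundaries. So \eqref{E:Dist} and \eqref{E:Jac} hold near $K_q$. The proofs of Proposition \ref{P:Gain} and Lemma \ref{L:Div} take place in neighborhoods of $K_q$ and $q$, and apply without change.

Let $\sigma(q)\in[0,\infty]$ be the supremum of those $s$ for which there is a neighborhood of $K_q$ on which all $uF^\gamma$ have order $s$. The function $\sigma$ is lower semicontinuous on $M$. By \eqref{E:Taylor} and Section \ref{SS:Index}, $s_m=\min(\sigma,m)$. By Lemma \ref{L:Div}, $\Sigma$ is the closure in $M$ of $\{\sigma<\infty\}$.

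Suppose that the restriction to $\Sigma$ of a smooth strictly plurisubharmonic function $\phi$ has a local maximum at $q_0$. After subtracting a small multiple of $|w-q_0|^2$, we may assume that the maximum is strict on $\Sigma\cap\overline B$, for a small ball $B$ centered at $q_0$. Then there is a $q_1\in M\cap B$ with $\sigma(q_1)<\infty$ and $\phi(q_1)>\sup_{\Sigma\cap bB}\phi$. Since $\sigma\ge0$, for large $\Lambda>0$ the function $\Lambda\phi-\sigma$ attains its maximum over $M\cap\overline B$ at a point $q\in B$ with $s=\sigma(q)<\infty$.

By Taylor's formula, there are a holomorphic quadratic polynomial $P$ with $P(q)=0$ and a $\lambda>0$ such that
\begin{align*}
 \sigma(w)\ge s+\Lambda(\phi(w)-\phi(q))\ge s+\re P(w)+\lambda|w-q|^2
\end{align*}
for $w\in M$ near $q$. Fix $m>2s+2$. If $U$ is a sufficiently small neighborhood of $K_q$, then (a) and (c) of Proposition \ref{P:Gain} hold, because $F(U\cap D_1)$ is close to $q$. Condition (b) holds because all $uF^\gamma$ have order $s-1/4$ near $K_q$. Hence $\sigma(q)\ge s_m(q)>s$. This contradiction proves Theorem \ref{T:Local}.

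\end{document}
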